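\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Mi}{\mathcal{M}^{\mathrm{irr}}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}

\title{The Chow and cohomology rings of moduli spaces of stable curves of genus at most nine}
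\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In each genus up to $8$, we determine the values of $n$ for which the rational Chow or cohomology ring of $\Mb_{g,n}$ is tautological. For $1\le g\le 8$, each ring is tautological exactly when $2g+3n\le 33$. We also prove that both rings are tautological for $\Mb_{9,n}$ with $n\le 3$. This extends a theorem of Canning and Larson, which covers $2g+n\le 14$ in genus at least $3$, and leaves eight pairs $(g,n)$ undecided. For $g=8,9$ we show that the Chow ring of $\M_{g,n}$ is tautological whenever $2g+n\le 23$, which is optimal.
\end{abstract}

\maketitle

\section{Introduction}

The rational Chow ring of $\Mb_g$ was computed by Mumford for $g=2$ \cite{Mum} and by Faber for $g=3$ \cite{Fab90}. Canning and Larson \cite{CL} proved that for $g\le 7$ it equals its tautological subring and maps isomorphically to cohomology. Because the boundary is built from moduli spaces of pointed curves, they studied the following problem.

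\begin{question}\label{q}
Which pairs $(g,n)$ satisfy $A^*(\Mb_{g,n})=R^*(\Mb_{g,n})$, and which satisfy $H^*(\Mb_{g,n})=RH^*(\Mb_{g,n})$?
\end{question}

Here we answer Question \ref{q} for all $n$ when $g\le 8$, and for all but two values of $n$ when $g=9$. In particular, the Chow and cohomology rings of $\Mb_9$ are tautological.

\subsection{Summary of previous work}
The following positive results are in the literature; see \cite{Lar} for a survey.
\begin{itemize}
\item Both rings of $\Mb_{g,n}$ are tautological for $g=0$ \cite{Keel} and for $g=1$, $n\le10$ \cite{Bel}. By \cite{CL}, the same holds for $g=2$, $n\le 9$ and for $g\ge3$, $2g+n\le14$.
\item In cohomology alone, one may add $(3,9)$, $(4,7)$, $(5,5)$, $(6,3)$, $(7,1)$ \cite{Lar}. Bradford, Iribar L\'opez, Kretschmer and Larson \cite{BIKL} obtain further cases, among them $(4,8)$ and $(5,6)$.
\item The Chow ring of $\M_{g,n}$ is tautological in the range given in the third row of the table below. The entries in genus $5$ and $7$ are due to Liu \cite{Liu1,Liu2} and to Canning--Larson--Payne \cite{CLP}, and the others to Canning--Larson \cite{CL,CL789}.
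\end{itemize}
In the other direction, van Zelm \cite{vZ}, building on \cite{GP}, found non-tautological algebraic classes in $H^*(\Mb_{g,n})$ for $g\ge2$ and $2g+n\ge24$. Faro and Tamborini \cite{FT} found such classes on $\M_{g,n}$ for $2\le g\le12$ and $2g+n\ge24$. Odd classes built from $H^{11}(\Mb_{1,11})$ go back to Pikaart \cite{Pik}. Those of degrees $13$ and $15$ are studied in \cite{CLPW,BIKL}.

\subsection{Statement of main results}

\begin{thm}\label{main}
Let $g\ge1$.
\begin{enumerate}
\item If $g\le9$, $2g+3n\le33$ and $2g+n\le21$, then $A^*(\Mb_{g,n})=R^*(\Mb_{g,n})$ and the cycle class map $A^*(\Mb_{g,n})\to H^*(\Mb_{g,n})$ is an isomorphism.
\item If $2g+3n\ge34$, then neither ring is tautological. If moreover $g\le 9$, then $\Mb_{g,n}$ has nonzero odd cohomology.
\end{enumerate}
\end{thm}

\begin{thm}\label{open}
We have $A^*(\M_{g,n})=R^*(\M_{g,n})$ in the range given in the last row below.
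\end{thm}

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|cccccccc}
\hfill $g$ &2&3&4&5&6&7&8&9\\ \hline
$\Mb_{g,n}$, by \cite{CL}: \hfill $n\le$ &9&8&6&4&2&0&--&--\\
$\Mb_{g,n}$, by Theorem \ref{main}: \hfill $n\le$ &9&9&8&7&7&6&5&3\\ \hline
$\M_{g,n}$, previously: \hfill $n\le$ &10&11&11&10&5&3&0&0\\
$\M_{g,n}$, by Theorem \ref{open}: \hfill $n\le$ &11&12&12&11&9&7&7&5
\end{tabular}
\end{center}

For $g\le8$, the inequality $2g+3n\le 33$ implies $2g+n\le 21$. Tautological cohomology implies polynomial point count \cite[Proposition 3.15]{CL}, and odd cohomology rules it out \cite{BE}. This gives the following.

\begin{cor}
For $1\le g\le8$, each of the following is equivalent to $2g+3n\le33$: the Chow ring of $\Mb_{g,n}$ is tautological; its cohomology ring is tautological; it has polynomial point count. In these cases $R^*(\Mb_{g,n})$ is Gorenstein.
\end{cor}

Combining Theorem \ref{open} with \cite{FT} gives a sharp statement for smooth curves.

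\begin{cor}
For $g=8,9$, we have $A^*(\M_{g,n})=R^*(\M_{g,n})$ if and only if $2g+n\le23$.
\end{cor}

\begin{rem}[The remaining cases]
Theorem \ref{main} and \cite{vZ} settle Question \ref{q} except for
\[(9,4),\ (9,5),\ (10,0),\ (10,1),\ (10,2),\ (10,3),\ (11,0),\ (11,1).\]
It is natural to guess that the answer is positive for these too, but we do not prove this. For the first two, Theorem \ref{open} treats the interior and we lack control of the boundary. For the next two, Theorem \ref{main} shows that all classes supported on the boundary are tautological.
\end{rem}

\subsection{Overview of the new techniques}
As in \cite{CL}, we stratify and present strata as open substacks of linear systems. Going past $2g+n=14$ requires three further ingredients.
\begin{enumerate}
\item \emph{Genus one vertices.} The boundary involves spaces $\Mb_{1,N}$ with infinite-dimensional Chow groups. Symmetry reduces their contribution to two graphs. For these, a self-intersection vanishes, and this forces a decomposition of the diagonal.
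\item \emph{Dependent points.} A cycle along which the markings satisfy a linear equivalence comes from fewer markings (Lemma \ref{res}). So we may continue beyond the range where the markings impose independent conditions.
\item \emph{Plane models.} We treat special curves of genus $6$ to $9$ as smooth curves on iterated blow-ups of the plane. Residual intersections show that the resulting classes are tautological. The same construction handles bielliptic curves with marked conjugate pairs.
\end{enumerate}

\subsection{Outline of the paper}
Section \ref{prelim} collects preliminaries. Section \ref{one} studies genus one vertices and proves Theorem \ref{main}(2). Section \ref{fill} reduces Theorem \ref{main}(1) to statements about irreducible curves. These are proved in Section \ref{low} for genus at most $5$, and in Sections \ref{plane}--\ref{end} for genus $6$ to $9$.

\subsection{Notations and conventions}
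We work over $\mathbb C$, so, unlike \cite{CL}, we make no claims about Chow rings in positive characteristic. All coefficients are rational. Numbered references to \cite{CL} are to the arXiv version.

We write $\Mi_{g,n}\subset\Mb_{g,n}$ for the open substack of irreducible curves, and $\pi:\C\to S$ for a universal curve. For $S$ over $\Mi_g$, set $S_n=S\times_{\Mi_g}\Mi_{g,n}$. The markings are $p_i$, and $P=\sum p_i$, $P_I=\sum_{i\in I}p_i$. The pullback of a class or bundle $L$ along a section $p$ is $L_p$.

\section{Preliminaries}\label{prelim}

\subsection{Tautological classes}
Following \cite{CL}, an open substack of $\Mb_{g,n}$ \emph{has $A^*=R^*$} if every class on it is the restriction of a tautological class. By excision, we may prove this by removing closed substacks one at a time, checking at each stage that the classes supported on the substack being removed are tautological.

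On the fiber power $\C^n$ over $\M_g$, the tautological ring is generated by $\kappa$ classes, $\psi$ classes and diagonals. These rings are preserved by pullback and pushforward along projections. Stratifying by diagonals shows that $\C^n$ has $A^*=R^*$ if $\M_{g,k}$ does for all $k\le n$.

\begin{thm}\label{known}
\leavevmode
\begin{enumerate}
\item $\Mb_{g,n}$ has $A^*=R^*$ if $g=0$, if $2g+n\le12$, or if $(g,n)=(2,9)$. Moreover $A^*(\M_{1,n})=\mathbb Q$ for $n\le10$ \cite{Keel,Bel,CL}.
\item $\M_8$ and $\M_9$ have $A^*=R^*$ \cite{CL789}.
\item Let $\I_{g,n}\subset\Mi_{g,n}$ be the hyperelliptic locus. For $n\le2g+6$, its Chow ring is generated by restrictions of tautological classes \cite[Theorem 6.2]{CL}.
\item For $g\ge4$ and $n\le g+7$, all classes on $\M_{g,n}$ supported on curves of gonality at most $3$ are tautological \cite[Lemma 9.9]{CL}.
\end{enumerate}
\end{thm}

\begin{thm}[Faber--Pandharipande {\cite[Theorem 5]{FP}}]\label{length}
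The partition of any irreducible representation of $\mathbb S_n$ occurring in $R^k(\Mb_{g,n})$ has at most
\[\min\bigl(k+1,\ 3g-2+n-k,\ \tfrac12(2g-1+n)\bigr)\]
parts. In particular, this bounds the number of markings in which a nonzero class of $R^k(\Mb_{g,n})$ can be alternating.
\end{thm}

We use the following standard fact without comment. The Chow ring of an open substack of an affine, projective or Grassmann bundle is generated over that of the base by the Chern classes of the tautological bundles. With rational coefficients, this includes Severi--Brauer fibrations, symplectic Grassmannians, and connected components of maximal orthogonal Grassmannians.

\subsection{Two basic lemmas}
The first is the spreading argument of Bloch and Srinivas \cite{BS}.

\begin{lem}\label{spread}
Let $X,Y_1,\dots,Y_r$ be smooth proper Deligne--Mumford stacks. Suppose correspondences $a_i\in A_*(Y_i\times X)$ induce a surjection $\bigoplus A_*(Y_i)\to A_*(X)$. Then they induce a surjection $\bigoplus A_*(T\times Y_i)\to A_*(T\times X)$ for every Deligne--Mumford stack $T$ of finite type.
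\end{lem}

\begin{proof}
Passing to a finite cover, we may assume that $T$ is a variety. By excision and noetherian induction, it suffices to prove surjectivity over $K=\mathbb C(T)$. By taking norms, it suffices to do so over $\overline K$. The stacks and correspondences are defined over a countable field $k\subset\mathbb C$, and $\overline K\cong\mathbb C$ over $k$. So this is the hypothesis.
\end{proof}

Taking the $Y_i$ to be points, we see that if $X=\Mb_{g,n}$ has $A^*=R^*$, then $A_*(T)\otimes R^*(X)\to A_*(T\times X)$ is surjective. This is the Chow--K\"unneth generation property (CKgP) of \cite{CL}, for Deligne--Mumford $T$. In particular the diagonal of $X$ is a sum of exterior products, which implies that the cycle class map is an isomorphism \cite[proof of Lemma 3.11]{CL}.

\begin{lem}\label{res}
Let $S$ be a Deligne--Mumford stack of finite type over $\Mi_g$, and $M$ a line bundle on its universal curve. Fix $i\in I$, and let $f:S_n\to S_{n-1}$ forget $p_i$. Every class supported on the closed locus where $\cO_C(P_I)\cong M|_C$ has the form
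\[f^*\alpha+c_1(M)_{p_i}\cap f^*\beta,\qquad \alpha,\beta\in A_*(S_{n-1}).\]
\end{lem}

\begin{proof}
On this locus, $p_i$ is determined by the other markings. So an integral closed substack $W$ of it maps birationally to the closure $W'$ of $f(W)$. On the generic fiber of $f^{-1}(W')\to W'$, the other markings have been removed, so the divisor $W$ has class $c_1(M)$. Hence $[W]-c_1(M)_{p_i}\cap f^*[W']$ is represented by divisors in $f^{-1}(W')$ that do not dominate $W'$. These are pullbacks, since $f$ is smooth with irreducible one-dimensional fibers.
\end{proof}

\section{Genus $1$ vertices}\label{one}

\subsection{Alternating classes}
Call a class on $\Mb_{1,I}$ \emph{alternating} if all permutations of $I$ act on it by their sign. Let $\pi_I:\Mb_{1,N}\to\Mb_{1,I}$ be the forgetful map. The next lemma is a Chow analogue of the description of the pure cohomology of $\M_{1,N}$ due to Getzler and Petersen; see \cite[Section 2.2]{CLP}.

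\begin{lem}\label{alt}
$A^*(\Mb_{1,N})$ is spanned by tautological classes, classes supported on the boundary, and classes $\pi_I^*\beta$ with $|I|\ge11$ and $\beta$ alternating.
\end{lem}

\begin{proof}
We may assume $N\ge 11$. Let $Q$ be the quotient of $A^*(\M_{1,N})$ by the pullbacks along all forgetful maps. By induction on $N$, it suffices to show that the transposition $(12)$ acts on $Q$ by $-1$.

Taking $p_N$ as origin, $\M_{1,N}$ is open in the fiber power $\E^{N-1}$ of the universal elliptic curve. For classes on $\E^{N-1}$, write $\equiv$ for equality in $Q$. Let $\iota_i$ be inversion on the $i$th factor. The quotient by inversion of the complement of the origin in $\E$ is an affine line bundle. So an $\iota_i$-invariant class is a pullback plus a class supported where $p_i$ is the origin. Hence $\iota_i\gamma\equiv-\gamma$ for all $\gamma$. In particular, classes supported on $p_1=\pm p_2$ vanish in $Q$.

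Suppose $\gamma$ is invariant under $(12)$. The sum map $\Sym^2\E\to\E$ is a $\pp^1$-bundle, and the diagonal is a multisection. So $\gamma\equiv s^*\delta$, where $s:\E^{N-1}\to\E^{N-2}$ adds the first two points. Since $\iota_1\iota_2$ acts trivially modulo $\equiv$, we may take $\delta$ invariant under inversion of the sum. Then $s^*\delta$ is a pullback from $\E^{N-3}$ plus a class supported on $p_1=-p_2$. Thus $\gamma\equiv0$.
\end{proof}

A \emph{star graph} is a stable graph $\Gamma$ with a \emph{central} vertex $v$ that meets every edge. Each \emph{outer} vertex $w\neq v$ has some genus $g_w$, number of edges $k_w$, and number of legs $n_w$. The gluing map is $\xi_\Gamma:\Mb_\Gamma\to\Mb_{g,n}$.

\begin{lem}\label{self}
Let $\Gamma$ be a star graph without loops whose central vertex has genus $1$, valence $11$ and at least one leg. Let $\epsilon$ be the projector onto the alternating part for the factor $\Mb_{1,11}$. Let $\Psi$ be the product of $-\psi$ over the outer ends of all edges. If $\beta\in A_*(T\times\Mb_{1,11})$ is alternating and $\alpha$ is a class on the product of the outer factors, then
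\[\epsilon\,\xi_\Gamma^*\xi_{\Gamma*}(\beta\otimes\alpha)=\beta\otimes\Psi\sum_{\sigma\in\Aut\Gamma}\sgn(\sigma)\,\sigma^*\alpha,\]
where $\sgn$ is the sign of the permutation of the edges. The same holds in cohomology.
\end{lem}

\begin{proof}
By Theorem \ref{length}, no nonzero class on $\Mb_{0,k+1}$ is alternating in $k$ markings, and none on $\Mb_{0,13}$ is alternating in $11$ markings. By the CKgP in genus $0$, it follows that $\beta$ pulls back to zero on each boundary divisor of $\Mb_{1,11}$, and that $\epsilon$ kills pushforwards from these divisors. The $\psi$ classes in genus $1$ are boundary classes, so $\psi_i\beta=0$.

The excess intersection formula \cite[Appendix A]{GP} writes $\xi_\Gamma^*\xi_{\Gamma*}$ as a sum over graphs $\Gamma'$ with two contractions to $\Gamma$, such that no edge is contracted by both. By the previous paragraph, a term contributes only if, for each contraction, the preimage of $v$ contains no contracted edge. Both preimages are then the vertex carrying a given leg of $v$, and both contractions keep exactly the edges at this vertex. So $\Gamma'\cong\Gamma$, and the terms are indexed by $\Aut\Gamma$. The excess class is $\prod(-\psi-\psi')$ over all edges, which acts as $\Psi$.
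\end{proof}

\subsection{Odd cohomology}

\begin{proof}[Proof of Theorem \ref{main}(2)]
By the discussion after Lemma \ref{spread}, it suffices to treat cohomology. If $g\ge10$, then $2g+n\ge24$ and we apply \cite{vZ}.

For $g\le9$, write $g=1+3j+r$ with $0\le r\le2$. Take $\Gamma$ as in Lemma \ref{self}, with $j$ outer vertices having $(g_w,k_w,n_w)=(2,2,0)$ and, if $r>0$, one more having $(g_w,k_w,n_w)=(r,1,0)$. It has $n_0=11-2j-\min(r,1)$ legs, and $34\le2g+3n_0\le36$. So $n\ge n_0$. Forgetful pullback is injective, so we may assume $n=n_0$.

Let $\beta\in H^{11}(\Mb_{1,11})$ be nonzero; it is alternating \cite[Section 2]{FP}. Let $\alpha$ be the product of the classes $\psi_1-\psi_2$ on the $j$ factors $\Mb_{2,2}$. Then $\sigma^*\alpha=\sgn(\sigma)\alpha$ for all $\sigma$. Also $\Psi\alpha\ne0$, because $\psi_1\neq0$ on $\Mb_{r,1}$ and
\[\int_{\Mb_{2,2}}\psi_1\psi_2(\psi_1-\psi_2)\psi_1^2=\frac1{384}-\frac{29}{5760}\ne0.\]
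By Lemma \ref{self}, the odd class $\xi_{\Gamma*}(\beta\otimes\alpha)$ is nonzero.
\end{proof}

\section{A filling criterion}\label{fill}

Call $(g,n)$ \emph{admissible} if $2\le g\le9$, $2g+3n\le33$ and $2g+n\le21$. Adding the last two inequalities gives $g+n\le13$.

\begin{prop}[Filling criterion]\label{crit}
Suppose that
\begin{enumerate}
\item whenever $m-t\le11$, every class on $\M_{2,m}$ that is symmetric in each of $t$ disjoint triples of markings is tautological;
\item $\Mi_{h,m}$ has $A^*=R^*$ for $h=3,4$ and $m\le12$, and for $5\le h\le9$ and $2h+m\le21$.
\end{enumerate}
Then $\Mb_{g,n}$ has $A^*=R^*$ for all admissible $(g,n)$.
\end{prop}

We assume (1) and (2) in this section, and fix an admissible pair. For a vertex $u$ of genus $g(u)$ and valence $n(u)$, set $\chi(u)=2g(u)-2+n(u)$. These positive integers add up to $2g-2+n\le19$. If $\chi(u)\le10$, the factor at $u$ has $A^*=R^*$ by Theorem \ref{known}(1).

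Let $\Omega_N\subset A^*(\Mb_{g,n})$ be spanned by $R^*$ and the classes $\xi_{\Gamma*}(\beta\otimes\alpha)$, where $\beta$ is any class at a genus $1$ vertex of valence at most $N$, and $\alpha$ is a product of tautological classes at the other vertices. Thus $\Omega_{10}=R^*$. Set $\Omega=\bigcup\Omega_N$.

\subsection{Reduction to genus $1$ vertices}

\begin{lem}\label{omega}
We have $A^*(\Mb_{g,n})=\Omega$.
\end{lem}

\begin{proof}
Let $Z_c$ be the closed locus where $\omega(P)$ has degree at most $c$ on every component. We show by induction on $c$ that classes supported on $Z_c$ lie in $\Omega$. For $c\le10$ they are tautological, by the CKgP.

For $c\ge11$, the locus $Z_c$ is covered by $Z_{c-1}$ and the images of the $\Mb_\Gamma$, where $\Gamma$ is a star graph without loops and $\chi(v)=c$. The outer vertices have $\chi\le8$. By the CKgP, we need only consider $\xi_{\Gamma*}(\beta\otimes\bigotimes\alpha_w)$, with $\alpha_w$ tautological and $\beta$ a class on the central factor $\Mb_{h,m}$. If $\beta$ is supported on reducible curves, this class is supported on $Z_{c-1}$. So only the restriction of $\beta$ to $\Mi_{h,m}$ matters. If $h\le1$ there is nothing to prove.

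Let $t$ be the number of outer vertices with $g_w=n_w=0$. Each has $k_w\ge3$, so $2t\le g-h$. Moreover,
\[m=n+g-h+\sum_w(1-g_w-n_w)\le g+n-h+t.\]
For $h=3,4$ this gives $m\le12$; here we use $g+n\le 12$ when $g=9$. We always have $2h+m\le21$. So assumption (2) settles $h\ge3$.

For $h=2$ we get $m-t\le11$. By Theorem \ref{length}, every partition occurring in $A^*(\Mb_{0,k})$ has fewer than $k/2$ parts, so it has a part of size at least $3$. Thus $A^*(\Mb_{0,k})$ is spanned by classes that are each symmetric in some three markings. Permuting the edges at an outer vertex is an automorphism of $\Gamma$. So, after averaging, we may assume that $\beta$ is symmetric in $t$ disjoint triples. By assumption (1), $\beta$ is a tautological class plus a class supported on reducible curves plus a pushforward from $\Mb_{1,m+2}$. All three contribute to $\Omega$.
\end{proof}

\subsection{Exceptional vertices}
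By Lemma \ref{alt}, $\Omega_N$ is spanned modulo $\Omega_{N-1}$ by classes
\begin{equation}\label{gen}
\gamma=\xi_{\Gamma*}\Bigl(\pi_I^*\beta\otimes\bigotimes_w\alpha_w\Bigr).
\end{equation}
Here $\Gamma$ is a star graph, possibly with loops, whose central vertex $v$ has genus $1$ and valence $N$. The set $I$ consists of at least $11$ half-edges at $v$, the class $\beta$ is alternating, and the $\alpha_w$ are homogeneous and tautological.

Let $j_w$ be the number of edges at $w$ that meet $I$. Call $w$ \emph{exceptional} if $n_w=0$ and $j_w=k_w=2g_w-1$. Call a loop \emph{exceptional} if it meets $I$.

Suppose $\Gamma_0$ consists of $v$ and some exceptional loops and vertices, with the remaining elements of $I$ as its legs. Formula \eqref{gen} for $\Gamma_0$ defines a class $\gamma_0$ on some $\Mb_{g_0,n_0}$. Let $s$ be the number of half-edges at $v$ that are missing from $\Gamma_0$. Pulling back to $\Mb_{g_0,n_0+s}$ and gluing on the rest of $\Gamma$, with its classes $\alpha_w$, defines a map $\Phi:A^*(\Mb_{g_0,n_0})\to A^*(\Mb_{g,n})$. Forgetful pullback distributes the $s$ new legs among the vertices in all ways. Hence
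\begin{equation}\label{phi}
\Phi(R^*)\subset R^*,\qquad\Phi(\Omega_{N'})\subset\Omega_{N'+s},\qquad\Phi(\gamma_0)\equiv\gamma \bmod \Omega_{N-1}.
\end{equation}

\begin{lem}\label{count}
If $\gamma\notin\Omega_{N-1}$, then $|I|=11$ and $\Gamma$ has at least two exceptional vertices.
\end{lem}

\begin{proof}
Since $\gamma\neq 0$, no loop has both half-edges in $I$. Averaging over automorphisms, we may take $\alpha_w$ to be alternating in its $j_w$ edges that meet $I$. Theorem \ref{length} gives $2j_w\le2g_w-1+k_w+n_w$. Adding $j_w\le k_w$, we find
\[3j_w\le2(g_w+k_w-1)+3n_w\]
unless $w$ is exceptional, in which case the left side is larger by $1$. Now $g-1$ is the number of loops plus $\sum(g_w+k_w-1)$. So if $e$ is the number of exceptional loops and vertices, then
\[3|I|\le2(g-1)+3n+e\le31+e.\]

An exceptional loop contributes $1$ to $g-1$, as does an exceptional vertex of genus $1$. Any other exceptional vertex contributes $3g_w-2\ge4$. Two exceptional loops are exchanged by an automorphism that acts on $I$ by a transposition, which forces $\gamma=0$. The same applies to two exceptional vertices of genus $1$ whose classes $\alpha_w\in R^*(\Mb_{1,1})$ have equal degree. So at most three of the $e$ contributions equal $1$. If $|I|\ge12$, then $e\ge5$ and $g\ge1+3+8$, which is false. Thus $|I|=11$ and $e\ge2$.

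It remains to exclude an exceptional loop. Take $\Gamma_0$ to be $v$ with this loop, so that $(g_0,n_0)=(2,10)$ and $N=12+s$. By Theorem \ref{known}(3), $\Mi_{2,10}=\I_{2,10}$ has $A^*=R^*$. The reducible curves in $\Mb_{2,10}$ come from graphs with two vertices, each with $\chi\le11$. All factors that occur have $A^*=R^*$, except $\Mb_{1,11}$. So $\gamma_0\in\Omega_{11}$, and \eqref{phi} gives $\gamma\in\Omega_{N-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
Suppose $\gamma\notin\Omega_{N-1}$. Let $\Gamma_0$ consist of $v$ and two exceptional vertices, and let $b\ge2$ be the sum of their genera. Then $(g_0,n_0)=(3b-3,13-2b)$. Adding up the values of $\chi$ gives
\[4b+7=2g_0+n_0\le2g+n\le21,\]
and the first inequality is an equality only if $\Gamma=\Gamma_0$. So $(g_0,n_0)$ is $(3,9)$ or $(6,7)$. By \eqref{phi} and Lemma \ref{omega}, it suffices to prove the proposition for these two pairs.

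We treat $X=\Mb_{3,9}$ and then $X=\Mb_{6,7}$. In each case, the preceding paragraph shows that
\[A^*(X)=R^*(X)+\operatorname{im}(a),\qquad a=\xi_{\Gamma*}\circ\epsilon,\]
for a single graph $\Gamma$ as in Lemma \ref{self}. Its outer factors are $\Mb_{1,1}\times\Mb_{1,1}$ in the first case and $\Mb_{1,1}\times\Mb_{2,3}$ in the second.

The transpose of the correspondence $a$ is $a^t=\epsilon\circ\xi_\Gamma^*$. We claim $a^t\circ a=0$. By Lemma \ref{self} and the CKgP, it suffices to show $\Psi\alpha=0$ whenever $\Aut\Gamma$ acts on $\alpha$ by $\sgn$. In the first case, such an $\alpha$ has degree $1$, and $\Psi$ has top degree. In the second case, Theorem \ref{length} shows that alternating classes on $\Mb_{2,3}$ have degree between $2$ and $4$. So they are killed by $\psi_1\psi_2\psi_3$. This proves the claim.

By Lemma \ref{spread} with $T=X$, the diagonal is $\Delta=\delta+a\circ c$, where $\delta$ is a sum of exterior products and $c$ is some correspondence. Expand $\Delta=\Delta^t\circ\Delta$. The term $c^t\circ a^t\circ a\circ c$ vanishes, and the other three terms are sums of exterior products. So the cycle class map of $X$ is an isomorphism. The even cohomology of $\Mb_{1,11}$ is spanned by strata classes \cite{Pet}, so $\epsilon$ kills it. Hence $\operatorname{im}(a)$ is homologically trivial, and therefore zero.
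\end{proof}

\section{Genus $2$ to $5$}\label{low}

\subsection{Genus $2$}

\begin{lem}\label{two}
Assumption (1) of Proposition \ref{crit} holds.
\end{lem}

\begin{proof}
By Theorem \ref{known}(3), $\C^k$ has $A^*=R^*$ for $k\le10$. Decompose $A^*(\C^{11})$ under the hyperelliptic involutions $\iota_1,\dots,\iota_{11}$ of the factors. Their product acts trivially, being isomorphic to the identity. Since $11$ is odd, each eigenvector is fixed by some $\iota_i$. It is then pulled back from a $\pp^1$-fibration over $\C^{10}$, so it is a polynomial in $\psi_i$ over $A^*(\C^{10})$. Thus $\C^{11}$ has $A^*=R^*$.

Let $J=\Pic^3(\C/\M_2)$. The map $\Sym^3\C\to J$ is a $\pp^1$-fibration, on which the sum of the three $\psi$ classes is relatively ample. So the classes on $\C^m$ that are symmetric in $t$ triples are generated by these sums and by pullbacks from $\C^{m-3t}\times J^t$.

The map $\C^2\to J$, $(q,q')\mapsto2q+q'$, is proper and surjective. So each class on $\C^{m-3t}\times J^t$ is the pushforward of a class on $\C^{m-t}$, and the latter is tautological. By flat base change, its pullback to $\C^m$ is obtained by applying $t$ copies of the correspondence $[\C^2\times_J\C^3]\in A^*(\C^5)=R^*(\C^5)$. Hence it is tautological.
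\end{proof}

\subsection{Curves on a fixed surface}

\begin{prop}\label{irr}
$\Mi_{g,n}$ has $A^*=R^*$ for $g=3,4$ and $n\le12$, and for $g=5$ and $n\le11$.
\end{prop}

The proof occupies the rest of this section. By Theorem \ref{known}(1), any class pulled back from an open substack of $\Mb_{g,2}$ is tautological. This applies to $[\I_{g,n}]$, so we may remove the hyperelliptic locus by Theorem \ref{known}(3). For $g=5$ we may likewise remove the image of the finite gluing map $\I_{4,n+2}\to\Mi_{5,n}$.

The remaining curves are canonically embedded \cite{Ros}. They are plane quartics if $g=3$, and cubic sections of a unique quadric of rank $3$ or $4$ if $g=4$. If $g=5$, choose three independent quadrics containing $C$. If they meet in a curve, it equals $C$ by degree. Otherwise two of them meet in a quartic surface that is not integral, so $C$ lies on a nondegenerate cubic surface. This is a smooth scroll or the cone over a twisted cubic.

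On the cone, the multiplicity of $C$ at the vertex is congruent to $8$ modulo $3$. So the vertex is a node, and the rulings make the partial normalization at that node hyperelliptic. We have removed these curves. On the smooth scroll, which is the blow-up of $\pp^2$ with exceptional curve $E$, the degree and genus force $C\sim5\ell-2E$. The scroll is then the intersection of the quadrics through $C$.

Apart from complete intersections in genus $5$, each stratum $S$ is therefore open in $[\,|C|/\Aut Y]$, where $Y$ is a plane, a quadric cone, a smooth quadric or a smooth scroll. Put $M=\omega_Y^{-1}|_C$. This has degree $13$ on the scroll; in the other cases it has degree $12$ and is a power of $\omega_C$. Since $H^1(\cO_Y)=H^2(\cO_Y)=0$,
\begin{equation}\label{h1}
H^1(Y,I_P(C))\cong H^1(C,\omega_C\otimes M(-P))\cong H^0(C,M^{-1}(P))^\vee.
\end{equation}
This vanishes unless $n=12$ and $\cO(P)\cong M$. Lemma \ref{res} reduces that locus to the case $n=11$. Away from it, $S_n$ is open in a projective bundle over an open substack of $[(Y^{\rm sm})^n/\Aut Y]$, and the relative hyperplane class is pulled back from $S$.

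For the plane and the cone, the Chow ring is thus generated over $A^*(S)$ by the $\psi_i$; note that the smooth locus of the cone is an affine bundle over a conic. For the smooth quadric, pass to the double cover of $S$ that orders the rulings. There the ring is generated by classes involving one marking each. So its invariant subring is generated by classes involving at most two.

For the scroll, $A^*(S_n)$ is spanned over $A^*(S)$ by products of one of $1,\psi_i,\psi_i^2,E_{p_i}$ for each $i$. Since $C\cdot E=2$ and the markings are distinct, a product of three of the $E_{p_i}$ vanishes. So each generator is a monomial in $\psi$ classes times a pullback from $S_2$. In all four cases, the classes supported on $S_n$ are tautological.

\subsection{Complete intersections in genus $5$}\label{five}
The linear relations among the conditions imposed on quadrics by $p_1,\dots,p_n$ form the space $H^0(\omega^{-1}(P))$. This line bundle has degree at most $3$. Two independent sections would give a trisecant line of $C$, which would lie on all three quadrics. So there is at most one relation up to scale.

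The locus with no relation is open in a Grassmann bundle of nets over the stack of $n$ points in $\pp^4$. So its Chow ring is generated by $\psi$ classes and pullbacks from $\Mi_5$. Let $Z_I$ be the reduced locus where there is a relation with support exactly $I$. Then $k=|I|\ge8$. We remove the $Z_I$ in order of increasing $k$, using the classical link between self-associated points and isotropic subspaces (see \cite{EP}).

Put $V=H^0(\omega)$ and $L_i=\omega_{p_i}$. The relation identifies the $L_i^{2}$, $i\in I$, with one line $N$. This gives a nondegenerate $N$-valued quadratic form on $\bigoplus_{I}L_i$. The relation says exactly that the image $\overline V$ of $V$ is isotropic. We have $\dim\overline V=4$ if $k=8$, and $\dim\overline V=5$ otherwise. So $k\ne9$, and $\overline V$ is a maximal isotropic subspace.

Conversely, choose in turn:
\begin{itemize}
\item lines $L_i$, $i\in I$, with identified squares, and a maximal isotropic $\overline V\subset\bigoplus L_i$;
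\item a five-dimensional space $V$ with a surjection to $\overline V$;
\item the other markings, subject to the open condition that there is only one relation;
\item a net of quadrics through all the markings.
\end{itemize}
The stack $Z_I\times B\G_m$ is open in the stack of these choices; the factor $B\G_m$ accounts for twisting $V$ by a line. It is irreducible, since a sign change exchanges the two families of isotropic subspaces when $k$ is even. After a finite \'etale cover that identifies the $L_i$, it is a tower of bundles of the standard kinds. So $A^*(Z_I)$ is generated by $\psi$ classes and the Chern classes of $V$, $\overline V$ and the net. These are restrictions of tautological classes: for $k=8$, the kernel of $V\to\overline V$ is $\omega(-P_I)_{p_i}$ with $i\in I$, which has class $2\psi_i$.

Finally, $[Z_I]$ is tautological by the Porteous formula. For $k=8$, it is the degeneracy locus of $\pi_*\omega\to\bigoplus_I L_i$, of the expected codimension $4$. For $k=8+e$ with $e>0$, it is the degeneracy locus of $\pi_*\omega^2\to\bigoplus_IL_i^2$, whose expected codimension is $5-e$. This is attained, since on each curve the divisors $P_I\sim K+D$, with $D$ effective of degree $e$, depend on at most $e+(e+3)$ parameters. This proves Proposition \ref{irr}. \qed

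\section{Plane curves}\label{plane}

\subsection{Construction of the stack}
A \emph{type} is a sequence $(d;m_1,\dots,m_k)$ with $m_1\ge\dots\ge m_k\ge2$ and
\[g=\binom{d-1}2-\sum\binom{m_j}2,\qquad\mu:=3d-\sum m_j>0.\]
Let $\mathcal B$ be the stack of towers $Y=Y_k\to\dots\to Y_0\cong\pp^2$, where $Y_j$ is the blow-up of $Y_{j-1}$ at an arbitrary point $x_j$. Let $\ell=-\frac13K_{Y_0}$, and let $E_j$ be the total transform of the $j$th exceptional curve. Let $\Y^n$ be the $n$th fiber power of the universal surface over $\mathcal B$. By the projective bundle and blow-up formulas, $A^*(\Y^n)$ is generated over $A^*(B\mathrm{PGL}_3)$ by the pullbacks of $\ell$ and the $E_j$ along the centers and along the $n$ points.

Let $\cS$ be the stack of towers together with a smooth connected curve $C\subset Y$ of class $\beta=d\ell-\sum m_jE_j$. It is separated over $\M_g$, since a point over $C$ is given by a net on $C$ and the successive points $x_j$. Put $M=\omega_Y^{-1}|_C$, which has degree $\mu$.

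Formula \eqref{h1} holds here too. So the locus in $\cS_n$ where $M^{-1}(P)$ has no sections is open in a projective bundle over an open substack of $\Y^n$. Taking $n=0$, we see that $\cS$, if nonempty, is smooth and irreducible of dimension $(2k-8)+(g-1+\mu)$. The universal curve has class $\beta+\zeta$, where $\zeta\in A^1(\cS)$ is a relative hyperplane class. By adjunction, on the universal curve we have
\begin{equation}\label{zeta}
\zeta=c_1(\omega)-K_Y-\beta.
\end{equation}

\subsection{Generators for the Chow ring}

\begin{lem}\label{pgens}
Suppose that $n\le\mu$, or that $n\le\mu+2$ and the type is $(7;2^8)$ or $(8;3,2^9)$. Then $A^*(\cS_n)$ is generated by $A^*(\Y^n)$ and $\zeta$.
\end{lem}

\begin{proof}
We induct on $n$. It remains to treat classes supported where $P\sim M+D$ with $D$ effective of degree $n-\mu$. Cancelling common points, we get $P_I\sim M+D$ with $I\neq\varnothing$ and $D$ disjoint from $P_I$. We claim that $D=0$ or $D=E_j|_C$ for some $j$. Granting this, the locus is a finite union of loci to which Lemma \ref{res} applies, and we are done.

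The claim is clear if $n\le\mu$. In the two special types $\deg D\le2$, and $\omega\otimes M^{-1}$ is the pullback of the very ample class $\ell$ on $Y_0$, respectively $2\ell-E_1$ on $Y_1$. No point $x$ of $D$ is a base point of $|M+D|$. By Riemann--Roch, every section of $\omega\otimes M^{-1}$ that vanishes on $D-x$ vanishes on $D$. This rules out $\deg D=1$. If $\deg D=2$, it shows that $D$ is contracted to a point of $Y_0$, respectively $Y_1$. That point is a double point of the image of $C$, so it is one of the centers $x_j$, and $D=E_j|_C$.
\end{proof}

\subsection{Pushing forward}
We now realize these generators on fiber powers of the universal curve. The construction combines degeneracy loci, as in \cite{Fab99}, with the double point formula \cite[Chapter 9]{Ful}.

Let $U\subset\M_g$ be an open substack whose curves have no $g^2_{d-1}$; we work over $U$. Let $D=r_1+\dots+r_d$ be the universal divisor over $\C^d$, and let $\psi_D=\sum\psi_{r_i}$. Let $\G\to\C^d$ be the Grassmann bundle of rank $2$ subbundles $F\subset\pi_*\cO_D(D)$. Call a class on $\G\times_U\C^N$ \emph{tautological} if it is a polynomial in $c_i(F)$ and tautological classes of $\C^{d+N}$. Such classes push forward to tautological classes.

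The zero locus $T_0\subset\G$ of $F\to R^1\pi_*\cO$ parametrizes nets $V\subset H^0(\cO(D))$ containing $1$. They have no base points, so they define maps $f_0:C\to Y_0=\pp^2$. Given $T_{j-1}$ and $f_{j-1}:C\to Y_{j-1}$, let $T_j$ parametrize in addition an ordered divisor $D_j=q_{j1}+\dots+q_{jm_j}$ that $f_{j-1}$ contracts to a point $x_j$. Suppose that
\begin{equation}\label{exact}
f_{j-1}^{-1}(x_j)=D_j\quad\text{at every point of }T_j.
\end{equation}
Then $f_{j-1}$ lifts over $T_j$ to a map $f_j:C\to Y_j$, and we can continue. Each $T_j$ is closed in some $\G\times_U\C^N$, so it is proper over $U$.

We have $f_j^*\ell=D-\frac13c_1(V)$, $f_j^*E_i=D_i$ and $V/\cO=F$. So classes on the fiber powers of the universal surfaces pull back, along any of our marked points, to restrictions of tautological classes.

\begin{lem}\label{virt}
There is a cycle $\tau_j$ on $T_j$ of dimension $e_j=3d+g-7-\sum_{i\le j}(m_i-2)$ whose class in $\G\times_U\C^N$ is tautological. Every irreducible component of $T_j$ of dimension $e_j$ occurs in $\tau_j$ with positive coefficient.
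\end{lem}

\begin{proof}
Let $\tau_0$ be the localized top Chern class. We add the points $q_{ji}$ one at a time; let $T$ be the space obtained so far. For $i=1$, the next space is the universal curve $\C_T$, and we pull back the cycle.

For $i>1$, put $D'=q_{j1}+\dots+q_{j,i-1}$ and $\mathcal N=x_j^*T_{Y_{j-1}}$. The next space is the residual scheme $R\subset\C_T$ to $D'$ in $f_{j-1}^{-1}(x_j)$. It is locally defined by two equations. For integral $W\subset T$, let $R_W=R\cap\C_W$, and replace $[W]$ by the residual class
\[\rho[W]=\{c(\mathcal N(-D'))\cap s(R_W,\C_W)\}_{\dim W-1}.\]
By \cite[Theorem 9.2]{Ful}, its pushforward to $\C_T$ is
\[\bigl(f_{j-1}^*[x_j]-c_1(\mathcal N)D'+D'^2\bigr)\cap[\C_W].\]
The class $f_{j-1}^*[x_j]$ is the pullback of the diagonal of the universal surface. So the factor in parentheses is the restriction of a tautological class. This proves the first assertion.

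If $R_W$ has codimension $2$, then $\rho[W]$ is a positive combination of all its components. Suppose $R$ has the expected dimension at a point. Since $R$ is defined by two equations, $T$ has the expected dimension at the image of that point. The second assertion follows by induction.
\end{proof}

\begin{prop}\label{push}
Fix a type and $n$ as in Lemma \ref{pgens}. Suppose that \eqref{exact} holds for all $j\le k$, and that $f_0$ is birational onto its image at every point of $T_k$. Then $\cS|_U\to U$ is proper, and every class on $U_n$ supported over its image is tautological.
\end{prop}

\begin{proof}
The image of $f_k$ is an integral curve of arithmetic genus $g$ with normalization $C$. So $f_k$ is an embedding, and we obtain a surjection $u:T_k\to\cS|_U$. As $T_k$ is proper over $U$, so is $\cS|_U$.

The fibers of $u$ record a line section and orderings of divisors. They have dimension $2$, and $\psi_D$ is ample on them. So $\dim T_k=\dim\cS+2=e_k$, and Lemma \ref{virt} gives $u_*(\psi_D^2\cap\tau_k)=c[\cS|_U]$ with $c>0$. After base change to $U_n$, every $\gamma\in A^*(\cS_n)$ satisfies
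\[c\gamma=u_*(u^*\gamma\cdot\psi_D^2\cap\tau_k).\]
By Lemma \ref{pgens}, and \eqref{zeta} evaluated at $r_1$, the class $u^*\gamma$ is the restriction of a tautological class. So the pushforward of $\gamma$ to $U_n$ is tautological. Proper surjections are surjective on Chow groups, which finishes the proof.
\end{proof}

\section{Bielliptic curves}\label{biell}

Let $6\le g\le9$, and let $U\subset\M_g$ consist of the curves with no $g^1_3$ and no $g^2_5$. A bielliptic involution is unique when $g\ge6$. Let $B_m\subset\C^{2m}|_U$ be the locus of bielliptic curves with $m$ conjugate pairs. It is irreducible of dimension $2g-2+m$. The next lemma is a pointed counterpart of \cite{CL11}. The analogous class on $\M_{g,2m}$ is not tautological when $g+m=12$ \cite{vZ}.

\begin{lem}\label{bclass}
If $g+m\le11$, then $[B_m]$ is tautological.
\end{lem}

\begin{proof}
Form $T_k$ for the type $(6;2^k)$, where $k=10-g$. Condition \eqref{exact} holds, since a fiber of length at least $3$ would give a $g^1_3$. Each $f_0$ is birational or is a double cover of a smooth cubic $E$. Let $T^b\subset T_k$ be the closed locus of double covers, and let $T^s$ be the closure of its complement.

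As in Proposition \ref{push}, $T^s$ has dimension $e_k=g+11$. A point of $T^b$ consists of a bielliptic curve, a bundle $L\in\Pic^3(E)$, an ordered line section, and the points $q_{j1}$. So $T^b$ has pure dimension $(2g-2)+1+2+k=e_k$. By Lemma \ref{virt}, $\tau_k=\tau^s+\tau^b$, where both summands are positive combinations of all the respective components.

\emph{The case $m\le k$.} The bundle $\Lambda=\omega\otimes f_k^*\omega_Y$ has degree $0$ on fibers. The class $\theta=\pi_*(c_1(\Lambda)^2)$ is the restriction of a tautological class. When $f_k$ is an embedding, $C\sim-2K_Y$, so $\Lambda|_C$ is trivial by adjunction. Hence $\Lambda$ is pulled back from the base over $T^s$, and $\theta\cap\tau^s=0$. Therefore
\[\theta\,\psi_D^2\prod_{j>m}\psi_{q_{j1}}\cap\tau^b\]
pushes forward to a tautological class on $\C^{2m}$ under $(D_1,\dots,D_m)$. By dimension, this class is a multiple of $[B_m]$. The coefficient is a positive multiple of the degree of $\theta$ as $L$ varies in $\Pic^3(E)$, with $C$ and the $D_j$ fixed. This degree is nonzero by the Hodge index theorem on $\Pic^3(E)\times C$, because $\Lambda=\omega\otimes L^{-3}(\sum D_j)$ is not constant.

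\emph{The case $m=k+1$.} Apply the construction of Lemma \ref{virt} once more, adding a pair $D_{k+1}=q+q'$. As a set, $T_{k+1}$ consists of points of $T^b$ together with a conjugate pair. So $\psi_D^2\cap\tau_{k+1}$ pushes forward to a tautological multiple of $[B_{k+1}]$. We show that the coefficient is positive.

Over $T^s$, the residual scheme lies above $T^s\cap T^b$, so it has codimension $2$. Its residual class is effective, and $\psi_D$ is nef on the fibers over $B_{k+1}$. So this contribution is nonnegative.

Over a component of $T^b$, the residual scheme is the Cartier divisor $R$ where $q'$ is conjugate to $q$. The residual class is $(c_1(\mathcal N)-2D'-R)\cap[R]$. On a fiber over $B_{k+1}$, the curve and all the $D_j$ are fixed. There $D'$, $R$ and the $(E_j)_q$ are trivial, so the class in parentheses is $c_1(L_q^{3}\otimes\det H^0(L)^\vee)$. This is pulled back from a class of degree $1$ on $\Pic^3(E)$: if the Poincar\'e bundle is trivialized at the image of $q$, its pushforward has degree $-1$ \cite[Chapter VII]{ACGH}. So this contribution is positive.
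\end{proof}

\begin{prop}\label{bprop}
If $n\le9$ and $2g+n\le23$, then all classes on $U_n$ supported on bielliptic curves are tautological.
\end{prop}

\begin{proof}
Let $S$ parametrize an elliptic curve $(E,o)$, a line bundle $\eta$ isomorphic to $\cO((g-1)o)$, and a smooth curve $y^2=b$ in the total space of $\eta$. It is finite and surjective over the bielliptic locus. By completing the square, the curves $y^2+ay+b=0$ form a vector bundle $S'$ over $S$.

Passing through $n$ distinct points imposes affine linear conditions on $(a,b)\in H^0(\eta)\oplus H^0(\eta^2)\cong H^0(\omega_C^2)$. They are independent because $n<2g-2$. So $S'_n$ is open in an affine bundle over an open substack of a vector bundle over $\E^n\times B\G_m$. Hence $A^*(S_n)$ is generated by $A^*(\E^n)$ and $z=c_1(\eta)-(g-1)[o]$.

Since $A^*(\M_{1,k})=\mathbb Q$ for $k\le10$, the ring $A^*(\E^n)$ is spanned by products of divisors $[o]_{p_i}$ and of small diagonals on disjoint sets of indices. We have $\lambda_1=(g-1)z$ and $\psi_i=z+(g-1)[o]_{p_i}$, so $z$ and $[o]_{p_i}$ are pullbacks of tautological classes. A diagonal on three or more indices has empty preimage in $S_n$. A product of $m$ diagonals on disjoint pairs pushes forward to a multiple of the pullback of $[B_m]$. As $g+m\le11$, Lemma \ref{bclass} applies.
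\end{proof}

\section{General curves of genus $8$ and $9$}\label{mukai}

Let $(\Sigma,G)$ be $(G(2,6)\subset\pp^{14},\mathrm{SL}_6)$ if $g=8$, and $(LG(3,6)\subset\pp^{13},\mathrm{Sp}_6)$ if $g=9$. Let $U\subset\M_g$ consist of the curves with no $g^2_7$, respectively no $g^1_5$. Mukai \cite{Muk8,Muk9} proved that the curves in $U$ are exactly the transverse sections $\Sigma\cap\pp^{g-1}$, and that such a presentation is unique up to $G$. So the quotient $\cS$ by $G$ of the space of transverse sections is proper over $U$ and has the same coarse space; see also \cite{CL789}. By Theorem \ref{known}(2), all classes on $\cS$ are tautological.

\begin{prop}\label{mprop}
$U_n$ has $A^*=R^*$ for $2g+n\le23$.
\end{prop}

\begin{proof}
Let $V\to Q$ be the universal quotient on $\Sigma$, where $V$ has rank $6$. Over $A^*(BG)$, the ring $A^*([\Sigma/G])$ is generated by $c_1(Q)$ together with $\ch_2(Q)$ if $g=8$, or $\ch_3(Q)$ if $g=9$. These pull back to tautological classes on $\cS_1$. For $c_1(Q)$ this is adjunction. The normal bundle sequence of $C\subset\Sigma$ then shows that $\ch(T_\Sigma)$ is tautological. Finally, modulo polynomials in $c_1(Q)$ over $A^*(BG)$, we have $\ch_2(T_\Sigma)\equiv2\ch_2(Q)$ if $g=8$, and $\ch_3(T_\Sigma)=\ch_3(\Sym^2Q)\equiv7\ch_3(Q)$ if $g=9$.

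Where the markings are linearly independent, $\cS_n$ is open in a Grassmann bundle over an open substack of $[\Sigma^n/G]$, whose tautological bundle comes from $\cS$. So this locus has $A^*=R^*$. For $g=9$ it is everything, since $n\le 5$ and there is no $g^1_5$.

For $g=8$ we have $n\le7$ and there is no $g^2_7$, so the markings satisfy at most one linear relation. We argue as in Section \ref{five}. Let $Z_I$ be the locus where the relation has support $I$, and let $k=|I|$. Since $C$ is cut out by quadrics, $k\ge4$. The relation identifies the lines $\det Q_{p_i}$ for $i\in I$, giving a symplectic form on $\bigoplus_IQ_{p_i}$. It says exactly that the image $\overline V$ of $V$ is isotropic. In particular, $r=\dim\overline V\le k$.

The span $\pp^{k-2}$ of $P_I$ meets $\Sigma$ in a finite scheme. It lies in the span of a Grassmannian $G(2,r)\subset\Sigma$, which has codimension $\binom{r-2}2$ in its own span. So $k-2\le\binom{r-2}2$. Thus $r=5$ if $k=5$, and otherwise $r=6$ and $k\ge6$.

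Choose in turn the planes $Q_{p_i}$ with identified determinants, the isotropic subspace $\overline V$, the surjection $V\to\overline V$, the other markings, and a $\pp^7$ through all the markings. This shows that $Z_I$ is irreducible, and that $A^*(Z_I)$ is generated by restrictions of tautological classes and, if $k=5$, by $c_1(\overline V)$.

When $k=5$, the $\pp^3$ meets $G(2,5)$, which has degree $5$, transversally in the five points. So the tangent space of $G(2,5)$ at $p_i$ is isomorphic to the normal space of $\pp^3\subset\pp^9$. With $h=c_1(Q_{p_i})$, determinants give $5h-2c_1(\overline V)=10h-4c_1(\overline V)$. Thus $c_1(\overline V)=\frac52h$ is tautological too.

After removing the strata with smaller $k$, the locus $Z_I$ is the degeneracy locus of $\pi_*\omega\to\bigoplus_I\omega_{p_i}$. On it, $P_I$ is a fiber of a map to $\pp^1$ of degree $k$. The dimension of the Hurwitz space shows that $Z_I$ has the expected codimension $9-k$. So $[Z_I]$ is tautological by the Porteous formula.
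\end{proof}

\section{Conclusion in genus $6$ to $9$}\label{end}

\subsection{Tetragonal curves of genus $9$}

\begin{lem}\label{tet}
Let $U\subset\M_9$ consist of the curves with no $g^2_7$. For $n\le7$, all classes on $U_n$ supported on tetragonal curves are tautological.
\end{lem}

\begin{proof}
Let $A$ be a $g^1_4$ on a curve $C$ in $U$. By \cite{Sch}, $C$ lies in a $\pp^2$-bundle over $\pp^1$ of type $e_1\ge e_2\ge e_3\ge0$, with $\sum e_i=6$. The hyperplane class $H$ and the fiber class $R$ restrict to $K$ and $A$. Moreover $C=X_1\cap X_2$, where $X_i\sim2H-b_iR$, $b_1\ge b_2$ and $b_1+b_2=4$.

We claim that $e_3\ge1$ and $b_1=b_2=2$. This says that the cover lies in the substack denoted $\mathcal H^6_{4,9}$ in \cite{CL}. For $n\le7$, \cite[Lemmas 10.5 and 10.12]{CL} show that every class on $\mathcal H^6_{4,9,n}$ is the restriction of a class with tautological pushforward. So the claim implies the lemma.

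The series $|K-2A|$ has degree $8$ and dimension at least $2$. If $e_3=0$, its dimension is at least $3$, and subtracting a point gives a $g^2_7$. So $e_3\ge1$. Suppose $b_1\ge3$. If $e_3=1$, take a section $\sigma$ with $H\cdot\sigma=1$. It lies in $X_1$ and in the base locus of $|H-2R|$, and it meets $X_2$. So $|K-2A|$ has a base point, giving a $g^2_7$. If $e_3=2$, the bundle is $\pp^1\times\pp^2$, and $X_1$ has bidegree $(4-b_1,2)$. So $X_1$ contains some $\sigma=\pp^1\times\{x\}$. Since $X_2\cdot\sigma\ge3$, there is a divisor $D\subset\sigma\cap C$ of degree $3$. As $(H-R)\cdot\sigma=1$, it imposes at most two conditions on $|K-A|$. Then $h^0(A+D)\ge3$, which again gives a $g^2_7$.
\end{proof}

\subsection{Smooth curves}

\begin{proof}[Proof of Theorem \ref{open}]
For $g\le5$, apply Lemma \ref{two} with $t=0$ and Proposition \ref{irr}. For $g=6,7,8,9$ we have $n\le9,7,7,5$ respectively. We remove closed loci in the following order.

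\emph{Step 1: curves with a $g^1_3$ or a $g^2_5$.} Theorem \ref{known}(4) treats gonality at most $3$. A remaining curve with a $g^2_5$ is a smooth plane quintic. Proposition \ref{push} applies to these, with $k=0$ and $\mu=15$.

\emph{Step 2: curves with a $g^2_6$.} Remove the bielliptic curves using Proposition \ref{bprop}. Every remaining $g^2_6$ is birational and has only double points. Apply Proposition \ref{push} to the type $(6;2^{10-g})$, for which $\mu=2g-2>n$. Every curve of genus $6$ has a $g^2_6$, so that genus is finished.

\emph{Step 3: curves with a $g^2_7$.} Every $g^2_7$ is now birational, and its singular points have multiplicity at most $3$. Blowing up the triple points first, we obtain a point of $\cS$ for a type $(7;3^a,2^{15-g-3a})$, with $\mu=2g-9+3a$. We treat these types in order of decreasing $a$. Condition \eqref{exact} then holds, because a failure would give a model with more than $a$ triple points. We have $n\le\mu$, except for the type $(7;2^8)$, where $n\le\mu+2$. So Proposition \ref{push} applies. Every curve of genus $7$ has a $g^2_7$, and Proposition \ref{mprop} finishes genus $8$.

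\emph{Step 4: genus $9$ curves with a $g^1_5$.} Remove the tetragonal curves using Lemma \ref{tet}. If $A$ is a $g^1_5$ on a remaining curve, then $|K-A|$ is a $g^4_{11}$. By the secant plane formula \cite[Chapter VIII]{ACGH}, its virtual number of trisecant lines is
\[\tbinom93-2\tbinom92+\tbinom91=21\ne0.\]
So there is an effective divisor $D$ of degree $3$ with $h^0(A+D)\ge3$. The resulting $g^2_8$ contracts $D$ to a point.

Since there is no $g^1_4$, all fibers of a $g^2_8$ have length at most $3$. If one fiber has length $3$, the degree of the map onto its image divides $3$ and $8$, so the map is birational. Thus the curves with a $g^1_5$ are covered by the types $(8;3^a,2^{12-3a})$ with $a\ge1$, for which $\mu=3a$. We have $n\le\mu$ if $a\ge2$, and $n\le\mu+2$ if $a=1$. Apply Proposition \ref{push} in order of decreasing $a$, as in Step 3. Proposition \ref{mprop} now finishes genus $9$.
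\end{proof}

\subsection{Filling in the boundary}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Genus $1$ is covered by Theorem \ref{known}(1). For $g\ge2$ we check the assumptions of Proposition \ref{crit}. The first is Lemma \ref{two}. For $h\le5$, the second is Proposition \ref{irr}.

Let $6\le h\le9$ and $2h+m\le21$. By Theorem \ref{open}, $\M_{h,m}$ has $A^*=R^*$. Its complement in $\Mi_{h,m}$ is the image of the finite gluing map from $\Mi_{h-1,m+2}$. By induction on $h$, it follows that $\Mi_{h,m}$ has $A^*=R^*$.

Proposition \ref{crit} now gives $A^*(\Mb_{g,n})=R^*(\Mb_{g,n})$. The cycle class map is an isomorphism by the discussion after Lemma \ref{spread}.
\end{proof}

\end{document}
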